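\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\def\<{\langle}
\def\>{\rangle}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\LL{\mathcal{L}}
\def\eps{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the Boussinesq hypothesis for the 3D Navier--Stokes equations with transport-stretching noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Boussinesq hypothesis for the full 3D Navier--Stokes equations with transport-stretching noise, up to the lifespan of the limit equation. The viscosity and the total intensity of the noise are arbitrary, provided that no dyadic shell of frequencies carries much energy. The limit contains an eddy viscosity and an AKA term. As a consequence, such a noise yields global strong solutions with high probability, without hyperdissipation. A condition on the shells is necessary: for the usual single-shell noise, the convergence holds at small intensity and fails at large intensity.
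\end{abstract}

\section{Introduction}

\subsection{General comments}

According to Boussinesq \cite{Bous}, small turbulent eddies act on the large scales of a fluid as an additional viscosity. Flandoli and Luo \cite{FL24} turned this into a precise question about the vorticity equation
\begin{equation}\label{SNS}
d\omega+(\LL_v\omega-\nu\Delta\omega)\,dt=-\sum_j\LL_{\sigma_j}\omega\circ dW^j_t,\qquad \omega(0)=\omega_0,
\end{equation}
on the 3D torus. Here $\nu>0$, $\LL_XY=X\cdot\nabla Y-Y\cdot\nabla X$, the velocity $v$ is given by the Biot--Savart law, and the fields $\sigma_j$ model the eddies. This is also the circulation preserving noise of Holm \cite{Holm}. The question is whether, when the eddies become small at fixed total intensity, $\omega$ converges to the solution of a deterministic equation with larger viscosity.

The main theorem of \cite{FL24} gives a positive answer for the 2D-3C model, in which neither the solution nor the noise depends on $x_3$. It also identifies a first order term in the limit, the anisotropic kinetic alpha (AKA) effect. Our aim is to remove the 2D-3C reduction.

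\subsection{The stretching term and earlier results}

Scaling limits of this kind were introduced by Galeati \cite{Gal} for transport noise and made quantitative in \cite{FGL}. They need a bound on the solution that is uniform in the noise, and this usually comes from a conserved norm. For the 3D Navier--Stokes equations, the projected transport noise of \cite{FL21} conserves enstrophy. The transport noise on the velocity conserves energy; Agresti treated it first with hyperviscosity \cite{Ag24} and recently without \cite{Ag26}. The noise in \eqref{SNS} conserves neither quantity, and the coefficients $\nabla\sigma_j$ of its stretching part diverge in the limit.

Limits with stretching were obtained for the linear induction equation in \cite{BFL,BL}. The closest result to ours is due to Agresti, Butori and Luongo \cite{ABL}. They prove the scaling limit, global smoothness with high probability and enhanced dissipation for \eqref{SNS} with $\Delta$ replaced by an operator whose symbol grows faster than $|k|^2$, for instance by a logarithm. The extra dissipation makes the high mode noise a small perturbation. They describe the case of the true Laplacian as open.

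\subsection{The main results and the method}

What decides the matter is the energy of the noise \emph{in each dyadic shell}, compared with $\nu$. We prove three statements about \eqref{SNS}.
\begin{itemize}
\item If the shell energies are small, the Boussinesq hypothesis holds, with a rate, for any total intensity and any anisotropy (Theorem \ref{thm-limit}). This covers the vortex noise of \cite{FL24}, now with three dimensional initial data.
\item For every $\nu>0$ and every ball of initial data, a noise with finitely many modes gives global strong solutions and fast decay with high probability (Theorem \ref{thm-global}).
\item For the single-shell noise with intensity large compared with $\nu$, the hypothesis fails in every subcritical Sobolev norm (Theorem \ref{thm-fail}).
\end{itemize}

The positive results rest on a maximal $L^p_tL^2_x$ estimate for the linear equation, uniform in the noise (Proposition \ref{prop-max}). Eddies larger than a given mode of $\omega$ mostly transport it, and transport is compensated by the It\^o corrector. Smaller eddies send enstrophy to higher frequencies. This transfer is not small, but it goes in one direction, so it can be absorbed by a bounded Fourier weight which decreases at a rate set by the spectrum of the noise.

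The use of high integrability in time comes from \cite{Ag24,ABL}, and the use of the mild formulation from \cite{FGL}. Related Fourier computations appear in \cite{BGM} for the linear Kazantsev--Kraichnan model, and an energy with different weights on low and high modes appears in \cite{ABL}. The mechanism behind the negative result is Kazantsev's small-scale dynamo \cite{Kaz}.

Section 2 describes the noise and Section 3 states the results. Section 4 contains the a priori estimates, and Section 5 the proofs of the three theorems.

\section{The noise}

\subsection{The covariance function}

Let $\T^3=\R^3/(2\pi\Z)^3$ with normalized measure. We write $H^s$ for the real, mean zero, divergence free fields with norm $\|z\|_{H^s}^2=\sum_{\xi\ne0}|\xi|^{2s}|\hat z(\xi)|^2$, and set $L^2=H^0$, $\|\cdot\|=\|\cdot\|_{L^2}$. Frequencies range over $\Z^3\setminus\{0\}$. The dot product of complex vectors is bilinear.

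The $W^j$ are independent Brownian motions. The fields $\sigma_j\in L^2$ satisfy $\sum_j\|\sigma_j\|_{C^i}^2<\infty$ for all $i$, and we write $\LL_j=\LL_{\sigma_j}$. We assume spatial homogeneity, $\sum_j\sigma_j(x)\otimes\sigma_j(y)=Q(x-y)$, which means that
\begin{equation}\label{orth}
\sum_j\hat\sigma_j(k)\otimes\overline{\hat\sigma_j(l)}=\delta_{kl}\,\hat Q(k).
\end{equation}
The spectrum, the total intensity and the largest shell energy are
\[
q(k)=\operatorname{Tr}\hat Q(k)=\sum_j|\hat\sigma_j(k)|^2,\qquad \kappa=\sum_kq(k),\qquad \eps=\sup_{r>0}\sum_{r\le|k|<2r}q(k).
\]
The quantity $\|q\|_\infty\le\eps$ is comparable to the norm of the covariance operator on $L^2$. Summing over dyadic shells gives
\begin{equation}\label{low}
\sum_{|k|<r}|k|\,q(k)\le2\eps r,\qquad r>0.
\end{equation}
Since $\sum_j\partial_i\sigma_j\otimes\sigma_j=\partial_iQ(0)$, the formula
\[
\alpha b=\frac12\sum_j\sigma_j\times(b\cdot\nabla\sigma_j),\qquad b\in\R^3,
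\]
defines a constant matrix $\alpha$, which depends linearly on $\nabla Q(0)$.

\begin{definition}
Given $\nu,\delta>0$, the noise satisfies \emph{condition} $(S_\delta)$ if
\[
\text{either}\quad \eps\le\delta\nu\,e^{-\kappa/(\delta\nu)}\qquad\text{or}\quad\sup_k|k|^3q(k)\le\delta\nu .
\]
\end{definition}

\subsection{Examples}

\emph{Vortex noise.} Up to the size of the torus, the noise of \cite[Section 3.2]{FL24} has spectrum supported in $\Z^2\times\{0\}$, with $q^\ell(k)\le C(\Gamma_\ell^2|k|^{-2}+\gamma_\ell^2|k|^{-4})$. Here $\ell$ is the size of the vortices and $\Gamma_\ell^2\asymp1/\log\ell^{-1}$. If $\gamma_\ell/\Gamma_\ell$ converges as $\ell\to0$, then $\eps^\ell\le C/\log\ell^{-1}\to0$. Moreover $Q^\ell(0)$ and $\alpha^\ell$ converge, the latter by \cite[Proposition 3.6]{FL24}.

\emph{Isotropic noises.} Let $e_k=k/|k|$ and
\begin{equation}\label{iso}
\hat Q(k)=\tfrac12q(k)(I-e_k\otimes e_k),\qquad q\text{ radial}.
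\end{equation}
Then $\alpha=0$ because $Q$ is even, and $Q(0)=\frac\kappa3I$ by the symmetries of the lattice. We use two families, indexed by $N\ge2$ and normalized to have a fixed intensity $\kappa$.
\begin{itemize}
\item The \emph{multiscale noise} has $q(k)$ proportional to $|k|^{-3}\mathbf 1_{N\le|k|\le N^2}$. Here $|k|^3q(k)\le C\kappa/\log N$.
\item The \emph{single-shell noise}, as in \cite{FL21}, has $q(k)$ proportional to $|k|^{-a}\mathbf 1_{N\le|k|\le2N}$ for a fixed $a\ge0$. Here $|k|^3q(k)\le C_a\kappa$.
\end{itemize}

\section{Main results}

\subsection{Local well-posedness}

Put $A_Q=\nu\Delta+\frac12\dv(Q(0)\nabla\,\cdot\,)$ and $B(\omega)=\LL_v\omega=\curl\dv(v\otimes v)$. By Lemma \ref{lem-corr} below, the It\^o form of \eqref{SNS} is
\begin{equation}\label{Ito}
d\omega=\big(A_Q\omega+\curl(\alpha\omega)-B(\omega)\big)dt-\sum_j\LL_j\omega\,dW^j_t .
\end{equation}
A \emph{local strong solution} is a progressively measurable process on $[0,\tau)$, with paths in $C([0,\tau);L^2)\cap L^2_{\rm loc}([0,\tau);H^1)$, which satisfies \eqref{Ito} in $H^{-1}$ up to each of a sequence of stopping times $\tau_i\uparrow\tau$. Initial data are deterministic.

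\begin{proposition}\label{prop-local}
For $\omega_0\in L^2$, equation \eqref{Ito} has a unique maximal strong solution $(\omega,\tau)$, and
\begin{equation}\label{Serrin}
\P\Big(\tau<\infty,\ \int_0^\tau\|\omega\|^4dt<\infty\Big)=0 .
\end{equation}
\end{proposition}

\subsection{Scaling limit}

Consider a sequence of noises with covariances $Q^n$.

\begin{hypothesis}\label{hyp}
As $n\to\infty$:
\begin{itemize}
\item[(a)] $Q^n(0)\to\bar Q$;
\item[(b)] $\|q^n\|_\infty\to0$;
\item[(c)] $\alpha^n\to\bar\alpha$.
\end{itemize}
\end{hypothesis}

These are the 3D versions of conditions (a)--(c) in \cite[Hypothesis 3.3]{FL24}. Let $(\omega^n,\tau^n)$ be the maximal solutions with a common datum $\omega_0\in L^2$. Let $\bar\omega\in C([0,\bar T);L^2)$ be the maximal strong solution of
\begin{equation}\label{limit}
\partial_t\bar\omega+\LL_{\bar v}\bar\omega=\nu\Delta\bar\omega+\tfrac12\dv(\bar Q\nabla\bar\omega)+\curl(\bar\alpha\bar\omega),\qquad\bar\omega(0)=\omega_0 .
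\end{equation}
The last two terms are the eddy viscosity and the AKA term.

\begin{theorem}\label{thm-limit}
Let $0<\theta<s\le\frac14$ and $p>2/(s-\theta)$. There is $\delta_p>0$, depending only on $p$, with the following property. Assume Hypothesis \ref{hyp}, and that $(S_{\delta_p})$ holds for all large $n$. Then for every $T<\bar T$ there is $C$ such that, for all large $n$ and all $\zeta\in(0,1]$,
\begin{multline*}
\P\Big(\tau^n\le T\ \text{ or }\ \sup_{t\le T}\|\omega^n(t)-\bar\omega(t)\|_{H^{-s}}\ge\zeta\Big)\\
\le C\zeta^{-p}\Big(\|q^n\|_\infty^{\theta/3}+|Q^n(0)-\bar Q|+|\alpha^n-\bar\alpha|\Big)^p .
\end{multline*}
In particular, suppose that (a) and (c) hold and $\eps^n\to0$. Then, for every $\nu>0$, $\P(\tau^n>T)\to1$ and $v^n\to\bar v$ in probability in $C([0,T];H^r)$ for every $r<1$.
\end{theorem}

\begin{remark}\rm
The last assertion applies to the vortex noise with any $\omega_0\in L^2$. If $\omega_0$ does not depend on $x_3$, then \eqref{limit} is the limit system of \cite[Theorem 3.4]{FL24}, and $\bar T=\infty$. Indeed, the energy estimate for $\bar v_3$ bounds $\nabla\bar v_3$ in $L^2_tL^2_x$. The energy estimate for $\bar\omega_3$ then bounds it in $L^\infty_tL^2_x$, and Ladyzhenskaya's inequality gives $\frac d{dt}\|\nabla\bar v_3\|^2\le C\|\bar\omega_3\|^2\|\nabla\bar v_3\|^2$.

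We need no analogue of the sign condition on $\bar Q$ and the AKA matrix under which \cite{FL24} obtains convergence of the whole family. On the other hand, within the 2D-3C class, \cite{FL24} allows rougher $v_3(0)$ and horizontal noises with large shell energy. Theorem \ref{thm-fail} shows that large shell energies cannot be allowed in general in 3D.
\end{remark}

\subsection{Global solutions, and failure for single-shell noise}

\begin{theorem}\label{thm-global}
There is an absolute constant $C_1$ with the following property. Let $\nu,\kappa,R>0$ and suppose that $\mu:=\nu+\kappa/6\ge\max\{1,C_1R\}$. For the multiscale noise with $N$ large, depending on $\nu$ and $\kappa$, and for every $\omega_0$ with $\|\omega_0\|\le R$,
\[
\P\Big(\tau=\infty\ \text{ and }\ \|\omega(t)\|_{H^{-1/4}}\le4R\,e^{-\mu t/2}\ \text{ for all }t\ge0\Big)\ge1-C_{\nu,\kappa,R}\,N^{-4}.
\]
\end{theorem}

The single-shell noise satisfies Hypothesis \ref{hyp} for every $\kappa$, and Theorem \ref{thm-limit} applies to it when $\kappa\le\delta_p\nu/C_a$. At large intensity the opposite happens.

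\begin{theorem}\label{thm-fail}
There is an absolute constant $C_*$ with the following property. Let $\kappa\ge C_*\nu$ and $s\in(0,\frac12]$. Let $(\omega^N,\tau^N)$ be the maximal solution for the single-shell noise, with datum $\omega_0\in L^2\setminus\{0\}$. There is $c=c(s,\nu,\kappa)>0$ such that, for every $T>0$ and all large $N$,
\[
\P\Big(\tau^N>T\ \text{ and }\ \sup_{t\le T}\|\omega^N(t)\|_{H^{-s}}<cN^{\frac12-s}\Big)\le CN^{-1/2},
\]
with $C$ independent of $N$.
\end{theorem}

\begin{remark}\rm
Taking $s<\frac12$ shows that the conclusion of Theorem \ref{thm-limit} fails for every nonzero datum and every $T$. So Hypothesis \ref{hyp} alone is insufficient, and the condition $\sup|k|^3q(k)\le\delta_p\nu$ is optimal up to the value of the constant. Taking $s=\frac12$ shows that small data do not stay small in the critical norm, uniformly in $N$. This agrees with the doubt expressed in \cite[Section 1.2]{ABL} about small data without hyperviscosity.

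We do not know whether the exponential factor in the first alternative of $(S_\delta)$ is needed. Theorem \ref{thm-fail} does not assert blow-up, nor does it exclude convergence in supercritical norms. Theorem \ref{thm-limit} says nothing beyond time $\bar T$.
\end{remark}

\section{A priori estimates and proof of Proposition \ref{prop-local}}

\subsection{It\^o--Stratonovich corrector}

For divergence free fields we have $\LL_\sigma z=\curl(z\times\sigma)$.

\begin{lemma}\label{lem-corr}
For divergence free $z$, $\ \frac12\sum_j\LL_j^2z=\frac12\dv(Q(0)\nabla z)+\curl(\alpha z)$.
\end{lemma}

\begin{proof}
Let $Q_i$ be the $i$-th column of $Q(0)$. Then $\sum_j(\LL_jz)\times\sigma_j=\sum_{i=1}^3\partial_iz\times Q_i+2\alpha z$. Take the curl and use $\curl(\partial_iz\times Q_i)=Q_i\cdot\nabla\partial_iz$.
\end{proof}

\subsection{A priori estimates}

In this subsection $C$ denotes absolute constants, unless other dependence is indicated. We study the linear equation
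\begin{equation}\label{lin}
dz=(A_Qz+f)\,dt-\sum_j\LL_jz\,dW^j_t .
\end{equation}
Let $g$ be a bounded even real function, and $G$ the Fourier multiplier with symbol $g$. It\^o's formula reads
\begin{equation}\label{ItoG}
d\<Gz,z\>=\Big(P_g(z)-2\nu\sum_\xi g|\xi|^2|\hat z|^2+2\<f,Gz\>\Big)dt-2\sum_j\<Gz,\LL_jz\>dW^j_t,
\end{equation}
where $P_g(z)=\sum_j\<G\LL_jz,\LL_jz\>+\<\dv(Q(0)\nabla z),Gz\>$. We have
\[
\widehat{\LL_jz}(\eta)=i\sum_{\xi+k=\eta}b_j(\xi,k),\qquad b_j(\xi,k)=(\hat\sigma_j(k)\cdot\xi)\,\hat z(\xi)-(\hat z(\xi)\cdot k)\,\hat\sigma_j(k).
\]
Since $\hat\sigma_j(k)\cdot k=0=\hat z(\xi)\cdot\xi$,
\begin{equation}\label{bj}
|b_j(\xi,k)|\le2|\xi+k|\,|\hat\sigma_j(k)|\,|\hat z(\xi)| .
\end{equation}
By \eqref{orth}, terms with different $k$ are orthogonal after summation over $j$. Hence
\begin{equation}\label{Pg}
P_g(z)=\sum_{\xi,k,j}\Big(g(\xi+k)|b_j(\xi,k)|^2-g(\xi)|\hat\sigma_j(k)\cdot\xi|^2|\hat z(\xi)|^2\Big).
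\end{equation}

Call $g$ \emph{admissible} if, in addition, it is positive and locally Lipschitz on $\R^3\setminus\{0\}$ with $|\nabla\log g(\xi)|\le5/|\xi|$. For such $g$ set
\[
\Phi_g(\xi)=g(\xi)|\xi|\sum_{|k|\le|\xi|/3}|k|q(k)+\sum_{|k|>|\xi|/3,\ k\ne-\xi}q(k)\,g(\xi+k)|\xi+k|^2 .
\]

\begin{lemma}\label{lem-Fourier}
For admissible $g$ and $z\in H^1$,
\[
P_g(z)\le C\sum_\xi\Phi_g|\hat z|^2,\qquad\sum_j\<Gz,\LL_jz\>^2\le C\<Gz,z\>\sum_\xi\Phi_g|\hat z|^2 .
\]
\end{lemma}

\begin{proof}
Let $h=\sqrt g$. For $|k|\le|\xi|/2$, admissibility gives
\begin{equation}\label{slow}
\Big|\frac{g(\xi+k)}{g(\xi)}-1\Big|+\Big|\frac{h(\xi+k)}{h(\xi)}-1\Big|\le C\frac{|k|}{|\xi|}.
\end{equation}
If $|k|\le|\xi|/3$, then $|b_j|^2$ differs from $|\hat\sigma_j(k)\cdot\xi|^2|\hat z(\xi)|^2$ by at most $C|\xi||k||\hat\sigma_j(k)|^2|\hat z(\xi)|^2$. By \eqref{slow}, these terms of \eqref{Pg} are controlled by the first sum in $\Phi_g$. If $|k|>|\xi|/3$, drop the negative term and use \eqref{bj}. This proves the first bound.

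For the second bound we subtract a skew-symmetric part of the transport. Let $\chi(\xi,\eta)$ be the indicator of $|\eta-\xi|\le\frac12\min\{|\xi|,|\eta|\}$, and define
\[
\widehat{T_jy}(\eta)=i\sum_\xi\chi(\xi,\eta)\,\big(\hat\sigma_j(\eta-\xi)\cdot\xi\big)\,\hat y(\xi).
\]
The function $\chi$ is symmetric and $\hat\sigma_j(\eta-\xi)\cdot\xi=\hat\sigma_j(\eta-\xi)\cdot\eta$. Therefore $\<T_jy,y\>=0$. With $R_j=G^{1/2}\LL_j-T_jG^{1/2}$ we get $\<Gz,\LL_jz\>=\<G^{1/2}z,R_jz\>$.

Consider the contribution of $(\xi,k)$ to $\widehat{R_jz}(\eta)$, where $\eta=\xi+k$. By \eqref{slow} and \eqref{bj}, its modulus is at most $C|\hat\sigma_j(k)||\hat z(\xi)|$ times
\[
h(\xi)|k|\quad\text{if }\chi=1,\qquad\qquad h(\eta)|\eta|\quad\text{if }\chi=0 .
\]
If $|k|\le|\xi|/3$, then $\chi=1$. If $\chi=1$, then $h(\xi)|k|\le Ch(\eta)|\eta|$. Using \eqref{orth} again, we obtain $\sum_j\|R_jz\|^2\le C\sum_\xi\Phi_g|\hat z|^2$. The Cauchy--Schwarz inequality concludes the proof.
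\end{proof}

Next we construct the weight that absorbs the transfer to high frequencies.

\begin{lemma}\label{lem-weight}
Assume $(S_\delta)$. Then $\eps\le C\delta\nu$. Moreover there is a radial function $m$ with $1\le m\le e^{\kappa/(\delta\nu)}$ and $|\nabla\log m(\xi)|\le1/|\xi|$ such that
\begin{equation}\label{weight}
\sum_{|k|>|\xi|/3,\ k\ne-\xi}q(k)\,m(\xi+k)\le C\delta\nu\,m(\xi)\qquad\text{for all }\xi\in\Z^3\setminus\{0\}.
\end{equation}
\end{lemma}

\begin{proof}
Both alternatives of $(S_\delta)$ give $\eps\le C_0\delta\nu$ with an absolute $C_0\ge1$. Put $\beta=(2C_0\delta\nu)^{-1}$, so that $2\beta\eps\le1$, and
\[
U(r)=\sum_{|k|\ge r}q(k),\qquad V(r)=\sum_kq(k)\min\Big\{1,\frac{|k|}r\Big\},\qquad m(\xi)=e^{\beta V(|\xi|)}.
\]
We have $0\le V\le\kappa$. By \eqref{low}, $U\le V\le U+2\eps$ and $0\le-rV'(r)\le2\eps$. This gives the stated bounds on $m$ and $\nabla\log m$, and also
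\begin{equation}\label{mcomp}
m(\eta)\le m(\xi)\max\{1,|\xi|/|\eta|\}.
\end{equation}

\emph{The range $|k|\ge2|\xi|$.} Here $|\xi+k|\ge|k|/2$, so $m(\xi+k)\le2m(k)\le2e\cdot e^{\beta U(|k|)}$. The sphere of radius $r$ carries the mass $U(r)-U(r+)\le\eps$. Comparison with an integral yields
\[
\sum_{|k|\ge2|\xi|}q(k)e^{\beta U(|k|)}\le e^{\beta\eps}\int_0^{U(2|\xi|)}e^{\beta x}dx\le\frac{e^{1/2}}\beta\,m(\xi),
\]
and $\beta^{-1}=2C_0\delta\nu$.

\emph{The range $|\xi|/3<|k|<2|\xi|$.} It is covered by three dyadic shells. Under the first alternative of $(S_\delta)$, its contribution is at most $3\eps e^{\kappa/(\delta\nu)}\le3\delta\nu\,m(\xi)$. Under the second, by \eqref{mcomp}, it is at most
\[
27\delta\nu|\xi|^{-3}m(\xi)\sum_{0<|\eta|<3|\xi|}\max\{1,|\xi|/|\eta|\}\le C\delta\nu\,m(\xi).\qedhere
\]
\end{proof}

We shall use a standard consequence of the maximal inequality.

\begin{lemma}\label{lem-HL}
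Let $w_u(\xi)\ge0$ be nonincreasing in $u$, with $\int_0^\infty w_u(\xi)\,du\le M$ for all $\xi$. For $a\ge0$ and $1\le\gamma<\infty$,
\[
\Big\|\sum_\xi\int_0^tw_{t-r}(\xi)a(r,\xi)\,dr\Big\|_{L^\gamma(\R_+,dt)}\le C_\gamma M\Big\|\sum_\xi a(\cdot,\xi)\Big\|_{L^\gamma(\R_+)}.
\]
\end{lemma}

\begin{proof}
Test against $\psi\ge0$ in $L^{\gamma'}$. By monotonicity, $\int_r^\infty\psi(t)w_{t-r}(\xi)\,dt\le M\psi^*(r)$ for every $\xi$, where $\psi^*(r)=\sup_{u>0}u^{-1}\int_r^{r+u}\psi$. Since $\gamma'>1$, the Hardy--Littlewood inequality gives $\|\psi^*\|_{L^{\gamma'}}\le C_\gamma\|\psi\|_{L^{\gamma'}}$.
\end{proof}

The following is the key estimate. It involves no derivative of the noise and is uniform in time.

\begin{proposition}\label{prop-max}
For $p\in[4,\infty)$ there is $\delta_p>0$, depending only on $p$, such that the following holds under $(S_{\delta_p})$. Let $z$ be a local strong solution of \eqref{lin} on $[0,\rho)$ with $z(0)=z_0\in L^2$, where $f$ is progressively measurable with paths in $L^2_{\rm loc}([0,\rho);H^{-1})$. Then
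\[
\E\int_0^\rho\|z\|^pdt\le C'\Big(\|z_0\|^p+\E\int_0^\rho\|f\|_{H^{-2}}^pdt\Big),
\]
where $C'$ depends only on $p$, $\nu$ and an upper bound for $\kappa$.
\end{proposition}

\begin{proof}
By localization and monotone convergence, we may assume that the equation holds on $[0,\rho]$ and that $\rho$, $\sup_{[0,\rho]}\|z\|$ and $\int_0^\rho\|z\|_{H^1}^2dt$ are bounded. Assume $(S_\delta)$ with $\delta\le1$, and take $m$ from Lemma \ref{lem-weight}. For $u\ge0$ let
\[
g_u(\xi)=m(\xi)\,(1+\nu u|\xi|^2)^{-2}.
\]
These weights are admissible and nonincreasing in $u$. They satisfy
\[
g_0=m,\qquad-\partial_ug_u\le2\nu|\xi|^2g_u,\qquad\int_0^\infty\nu|\xi|^2g_u\,du=m .
\]
Define the kernels
\[
\tilde w_u=\nu|\xi|^2g_u/m,\qquad w_u=\Phi_{g_u}/m+\delta\tilde w_u .
\]
Both are nonincreasing in $u$. The first has integral $1$, and by \eqref{low} and Lemma \ref{lem-weight},
\begin{equation}\label{wint}
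\int_0^\infty w_u(\xi)\,du=\frac1{\nu|\xi|}\sum_{|k|\le|\xi|/3}|k|q(k)+\frac1\nu\sum_{\substack{|k|>|\xi|/3\\k\ne-\xi}}q(k)\frac{m(\xi+k)}{m(\xi)}+\delta\le C\delta .
\end{equation}
Set
\[
a(r,\xi)=\mathbf 1_{r\le\rho}\,m|\hat z(r,\xi)|^2,\qquad\tilde a(r,\xi)=\mathbf 1_{r\le\rho}\,m|\xi|^{-4}|\hat f(r,\xi)|^2,\qquad X(r)=\sum_\xi a(r,\xi).
\]

Fix $t$ and apply It\^o's formula to $r\mapsto\<G_{t-r}z(r),z(r)\>$ on $[0,t\wedge\rho]$. The final value is at least $X(t)$. Compared with \eqref{ItoG} there is one more term, coming from the time derivative of the weight, and it is absorbed by the viscous term. For the forcing we use
\[
2|\<f,G_uz\>|\le\sum_\xi g_u|\xi|^2\big(\delta\nu|\hat z|^2+(\delta\nu)^{-1}|\xi|^{-4}|\hat f|^2\big).
\]
With the first bound of Lemma \ref{lem-Fourier} we obtain
\begin{equation}\label{Xineq}
X(t)\le\<G_tz_0,z_0\>+\sum_\xi\int_0^t\Big(Cw_{t-r}\,a+\frac{\tilde w_{t-r}\,\tilde a}{\delta\nu^2}\Big)dr+|M(t)|,
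\end{equation}
where $M(t)=2\sum_j\int_0^{t\wedge\rho}\<G_{t-r}z,\LL_jz\>dW^j_r$.

Since $g_u\le m$, the second bound of Lemma \ref{lem-Fourier} and the Burkholder--Davis--Gundy inequality give, for each fixed $t$,
\[
\E|M(t)|^{p/2}\le C_p\,\E\Big(\sum_\xi\int_0^tw_{t-r}(\xi)\,X(r)\,a(r,\xi)\,dr\Big)^{p/4}.
\]
Let $[\,\cdot\,]$ denote the norm of $L^{p/2}(\Omega\times\R_+)$. Integrate in $t$ and apply Lemma \ref{lem-HL} with $\gamma=p/4$, together with \eqref{wint}. This yields $[M]\le C_p\sqrt\delta\,[X]$.

For the integral in \eqref{Xineq}, apply Lemma \ref{lem-HL} with $\gamma=p/2$. Also $\<G_tz_0,z_0\>\le(\sup m)(1+\nu t)^{-2}\|z_0\|^2$. Altogether,
\[
[X]\le C_p(\delta+\sqrt\delta)\,[X]+C_{p,\nu,\delta}\,e^{\kappa/(\delta\nu)}\Big(\|z_0\|^2+\big[\mathbf 1_{t\le\rho}\|f\|_{H^{-2}}^2\big]\Big).
\]
Choose $\delta=\delta_p$ so that $C_p(\delta+\sqrt\delta)\le\frac12$. Since $[X]<\infty$ and $X\ge\mathbf 1_{t\le\rho}\|z\|^2$, the result follows.
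\end{proof}

\subsection{Proof of Proposition \ref{prop-local}}

We use \cite[Theorem 3.3]{AV} on the triple $H^1\subset L^2\subset H^{-1}$. It applies to an equation $dz+A_0z\,dt=F(z)\,dt+B_0z\,dW$, with bounded linear $A_0:H^1\to H^{-1}$ and $B_0:H^1\to\ell^2(L^2)$ and with $F(0)=0$, provided that
\begin{gather*}
\<A_0z,z\>-\tfrac12\|B_0z\|^2_{\ell^2(L^2)}\ge c\|z\|_{H^1}^2-C\|z\|^2,\\
\|F(z)-F(z')\|_{H^{-1}}\le C(\|z\|_{H^{1/2}}+\|z'\|_{H^{1/2}})\|z-z'\|_{H^{1/2}}.
\end{gather*}
It gives a unique maximal solution such that, almost surely on $\{\tau<\infty\}$,
\begin{equation}\label{AVblow}
\sup_{t<\tau}\|\omega\|^2+\int_0^\tau\|\omega\|_{H^1}^2dt=\infty .
\end{equation}
In our case the first condition holds because $\sum_j\|\sigma_j\cdot\nabla z\|^2=-\<\dv(Q(0)\nabla z),z\>$ and the remaining terms are of lower order. The second follows by bilinearity from
\[
\|\LL_vz\|_{H^{-1}}\le\|v\|_{L^6}\|z\|_{L^3}\le C\|\omega\|\,\|z\|_{H^{1/2}}.
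\]

The same bounds and It\^o's formula give
\[
d\|\omega\|^2+\nu\|\omega\|_{H^1}^2dt\le C(1+\|\omega\|^4)\|\omega\|^2dt+dM_t,
\]
with $M$ a local martingale and $C$ depending on $\nu$ and the noise. Let $D_t=\exp(-C\int_0^t(1+\|\omega\|^4)dr)$. The process $D_t\|\omega(t)\|^2+\nu\int_0^tD_r\|\omega\|_{H^1}^2dr$ is dominated by a nonnegative local martingale on $[0,\tau)$, so it is almost surely bounded. On the event in \eqref{Serrin}, $D$ is bounded away from zero, which contradicts \eqref{AVblow}. \qed

\section{Scaling limit and proofs of the main theorems}

\subsection{Proof of Theorem \ref{thm-limit}}

Let $\theta,s,p$ be as in the theorem; note that $p>8$. Since $H^{3/4}\subset L^4$ and $s\le\frac14$,
\begin{equation}\label{Blip}
\|B(\omega)-B(\omega')\|_{H^{-2}}\le C(\|\omega\|_{H^{-s}}+\|\omega'\|_{H^{-s}})\|\omega-\omega'\|_{H^{-s}}.
\end{equation}
For $t\in[0,\infty]$ write
\[
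\|y\|_{\mathcal X_t}=\|y\|_{L^\infty(0,t;H^{-s})}+\|y\|_{L^p(0,t;H^{-s})},
\]
with the convention $\|y\|_{\mathcal X_0}=\|y(0)\|_{H^{-s}}$. We first show that the stochastic convolution is small.

\begin{lemma}\label{lem-Z}
Let $S(t)$ have symbol $e^{-t\lambda(\xi)}$, where $\lambda$ is even and $\lambda(\xi)\ge\frac\nu2|\xi|^2$. For progressively measurable $y\in L^p(\Omega\times\R_+;L^2)$, the process $Z(t)=\sum_j\int_0^tS(t-r)\LL_jy\,dW^j_r$ satisfies
\[
\E\|Z\|_{\mathcal X_\infty}^p\le C\|q\|_\infty^{\theta p/3}\ \E\int_0^\infty\|y\|^pdt,
\]
where $C$ depends only on $\theta,s,p,\nu$ and an upper bound for $\kappa$.
\end{lemma}

\begin{proof}
Splitting the sum at $|\eta|=\|q\|_\infty^{-1/3}$ gives, for every $\xi$,
\[
\sum_{\eta\ne0}q(\eta-\xi)|\eta|^{-2\theta}\le C(1+\kappa)\|q\|_\infty^{2\theta/3}.
\]
Hence, by \eqref{orth} and \eqref{bj},
\begin{align*}
\sum_j\|S(u)\LL_jy\|_{H^{-s}}^2&\le4\sum_\xi|\hat y(\xi)|^2\sum_{\eta\ne0}q(\eta-\xi)|\eta|^{2-2s}e^{-\nu u|\eta|^2}\\
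&\le C\|q\|_\infty^{2\theta/3}\,u^{-1+s-\theta}e^{-\nu u/2}\,\|y\|^2 .
\end{align*}
Choose $\gamma$ with $1/p<\gamma<(s-\theta)/2$. The factorization formula \cite[Section 5.3]{DPZ} reads
\begin{gather*}
Z(t)=\frac{\sin\pi\gamma}\pi\int_0^t(t-r)^{\gamma-1}S(t-r)Y(r)\,dr,\\
Y(r)=\sum_j\int_0^r(r-r')^{-\gamma}S(r-r')\LL_jy\,dW^j_{r'}.
\end{gather*}
The function $u^{-2\gamma-1+s-\theta}e^{-\nu u/2}$ is integrable. So the Burkholder--Davis--Gundy and Young inequalities give
\[
\E\int_0^\infty\|Y\|_{H^{-s}}^pdr\le C\|q\|_\infty^{\theta p/3}\,\E\int_0^\infty\|y\|^pdt .
\]
Finally $u^{\gamma-1}e^{-\nu u/2}\in L^1\cap L^{p'}$, so $\|Z\|_{\mathcal X_\infty}\le C\|Y\|_{L^p(\R_+;H^{-s})}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
Take $\delta_p$ from Proposition \ref{prop-max} and $n$ large. We drop the index $n$. All constants are independent of $n$, because $\kappa^n$ and $\alpha^n$ are bounded. Let
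\[
\rho=T\wedge\tau\wedge\inf\{t<\tau\wedge T:\ \|\omega(t)-\bar\omega(t)\|_{H^{-s}}\ge1\}.
\]
On $[0,\rho)$, the process $\omega$ solves \eqref{lin} with $f=\curl(\alpha\omega)-B(\omega)$. By \eqref{Blip}, $\|f\|_{H^{-2}}\le C$ on this interval. Proposition \ref{prop-max} gives
\begin{equation}\label{unif}
\E\int_0^\rho\|\omega\|^pdt\le C .
\end{equation}
By \eqref{Serrin}, it follows that $\rho<\tau$ almost surely.

Let $S(t)=e^{tA_Q}$, and let $Z$ be as in Lemma \ref{lem-Z} with $y=\mathbf 1_{[0,\rho]}\omega$. For $t\le\rho$, the difference $e=\omega-\bar\omega$ satisfies
\[
e(t)=\int_0^tS(t-r)\big(\curl(\alpha e)-B(\omega)+B(\bar\omega)+\mathcal E\big)dr-Z(t),
\]
where
\[
\mathcal E=\tfrac12\dv\big((Q(0)-\bar Q)\nabla\bar\omega\big)+\curl\big((\alpha-\bar\alpha)\bar\omega\big).
\]
Put $\mathsf d=|Q(0)-\bar Q|+|\alpha-\bar\alpha|$. Then $\|\mathcal E\|_{H^{-2}}\le C\mathsf d$ on $[0,T]$. Since $\|S(u)\|_{H^{-2}\to H^{-s}}\le Cu^{-1+s/2}$, inequality \eqref{Blip} gives
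\[
\|e(t)\|_{H^{-s}}\le C\mathsf d+\|Z\|_{\mathcal X_\infty}+C\int_0^t(t-r)^{-1+s/2}\|e(r)\|_{H^{-s}}dr,\qquad t\le\rho .
\]
The singular Gronwall lemma \cite[Lemma 7.1.1]{Henry} yields $\sup_{t\le\rho}\|e\|_{H^{-s}}\le C(\mathsf d+\|Z\|_{\mathcal X_\infty})$. By Lemma \ref{lem-Z} and \eqref{unif},
\[
\E\sup_{t\le\rho}\|e\|_{H^{-s}}^p\le C\big(\mathsf d+\|q\|_\infty^{\theta/3}\big)^p .
\]

If $\rho<T$, then $\|e(\rho)\|_{H^{-s}}=1$ by continuity. If $\rho=T$, then $\tau>T$. So the event in the theorem is contained, up to a null set, in $\{\sup_{t\le\rho}\|e\|_{H^{-s}}\ge\zeta\}$. Markov's inequality proves the estimate.

Finally, if $\eps^n\to0$ and (a) holds, then (b) holds, and for each $\delta>0$ condition $(S_\delta)$ holds for large $n$. Thus every $s\in(0,\frac14]$ is allowed.
\end{proof}

\subsection{Proof of Theorem \ref{thm-global}}

Take $s=\frac14$, $\theta=\frac18$ and $p=32$. For $N$ large, the multiscale noise satisfies $(S_{\delta_p})$ and $\|q\|_\infty\le C\kappa N^{-3}$. Here $A_Q=\mu\Delta$ and $\alpha=0$. The process $y=e^{\mu t/2}\omega$ solves \eqref{lin} with
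\[
f=\tfrac\mu2y-e^{-\mu t/2}B(y).
\]
Let $\rho=\tau\wedge\inf\{t<\tau:\|y\|_{\mathcal X_t}\ge4R\}$. By \eqref{Blip}, $\|f\|_{L^p(0,\rho;H^{-2})}\le C_{\mu,R}$. Proposition \ref{prop-max} gives
\[
\E\int_0^\rho\|y\|^pdt\le C_{\nu,\kappa,R}.
\]
By \eqref{Serrin}, almost surely on $\{\rho<\infty\}$ we have $\rho<\tau$, and hence $\|y\|_{\mathcal X_\rho}=4R$.

Let $S(t)=e^{t\mu(\Delta+1/2)}$, so that $\lambda(\xi)=\mu(|\xi|^2-\frac12)\ge\frac\mu2|\xi|^2$. Let $Z$ be as in Lemma \ref{lem-Z} for the process $\mathbf 1_{[0,\rho)}y$. Up to time $\rho$,
\[
y(t)=S(t)\omega_0-\int_0^tS(t-r)e^{-\mu r/2}B(y)\,dr-Z(t).
\]
Since $\mu\ge1$, the first term has $\mathcal X_\infty$ norm at most $2R$. Next,
\[
\|S(u)\|_{H^{-2}\to H^{-1/4}}\le C(\mu u)^{-7/8}e^{-\mu u/4},
\]
and the integral of this bound over $\R_+$ is $C/\mu$. By \eqref{Blip}, the second term has $\mathcal X_\rho$ norm at most $C\mu^{-1}(4R)^2$. This is at most $R$ if $C_1$ is a large enough absolute constant.

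Thus $\rho<\infty$ forces $\|Z\|_{\mathcal X_\infty}\ge R$. By Lemma \ref{lem-Z}, this has probability at most $C_{\nu,\kappa,R}N^{-\theta p}=C_{\nu,\kappa,R}N^{-4}$. On $\{\rho=\infty\}$ we have $\tau=\infty$ and $\|y(t)\|_{H^{-1/4}}\le4R$ for all $t$. \qed

\subsection{Proof of Theorem \ref{thm-fail}}

We construct a quadratic form whose drift is of order $N^2$ for as long as the solution stays in the ball of the theorem. Throughout, the noise is the single-shell one and $r=|\xi|$. The differential expression in \eqref{KA} below is the adjoint of the classical one for the magnetic spectrum in dynamo theory \cite{Kaz,KA}.

\begin{lemma}\label{lem-dynamo}
There is an absolute constant $\Lambda\ge1$ such that $g_1(\xi)=e^{-r/(\Lambda N)}$ satisfies, for all large $N$ and all $z\in H^1$,
\[
P_{g_1}(z)\ge\frac\kappa{400}\sum_\xi\Big(N^2+\frac{r^2}{\Lambda^2}\Big)g_1(\xi)|\hat z(\xi)|^2 .
\]
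\end{lemma}

\begin{proof}
Write $g=g_1$, with primes for radial derivatives. Put $x=r/(\Lambda N)$, $b=\hat z(\xi)$ and $c_k=e_k\cdot\xi/r$. By \eqref{iso} and $b\cdot\xi=0$, the contribution of $\xi$ to \eqref{Pg} is
\[
\Pi=\sum_k\frac{q(k)}2\Big\{\big(g(\xi+k)-g(\xi)\big)r^2(1-c_k^2)|b|^2+2g(\xi+k)|b\cdot e_k|^2\big(k\cdot\xi+|k|^2\big)\Big\}.
\]
We claim that
\begin{align}
\Pi={}&\sum_k\frac{q(k)|k|^2}2\Big\{\tfrac12\big(r^2g''c_k^2+rg'(1-c_k^2)\big)(1-c_k^2)|b|^2+2|b\cdot e_k|^2(rg'c_k^2+g)\Big\}\notag\\
&+O\big(\Lambda^{-1}\kappa N^2(1+x^2)\,g\,|b|^2\big),\label{Taylor}
\end{align}
with an absolute implied constant. In both cases below, the terms odd in $k$ cancel in the sum.

If $r<4N$, then $g(\xi+k)-g(\xi)$, $rg'$ and $r^2g''$ are all $O(g/\Lambda)$, and the claim follows.

If $r\ge4N$, then on the segment from $\xi$ to $\xi+k$ we have $|\nabla^ig|\le Cr^{-i}(x+x^i)g(\xi)$ for $i=1,2,3$. Expand $g(\xi+k)$ to second order in the first term of $\Pi$, to first order in the term with $k\cdot\xi$, and to order zero in the term with $|k|^2$. Since $|k|\le2N$, the remainders in the braces are at most
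\[
CN^3r^{-1}(x+x^3)g|b|^2=C\Lambda^{-1}N^2(1+x^2)g|b|^2 .
\]
This proves \eqref{Taylor}.

As $N\to\infty$, the law of $e_k$ under the normalized weights $q(k)|k|^2$ tends to the uniform law on the sphere, by convergence of Riemann sums. For the uniform law, the averages of
\[
c_k^2(1-c_k^2),\qquad(1-c_k^2)^2,\qquad|b\cdot e_k|^2,\qquad c_k^2|b\cdot e_k|^2
\]
are $\frac2{15}$, $\frac8{15}$, $\frac13|b|^2$ and $\frac1{15}|b|^2$. These are polynomials of degree at most four in $e_k$, so the convergence is uniform in the directions of $\xi$ and $b$. Up to an error $o(1)(1+x^2)g|b|^2$, the average of the braces in \eqref{Taylor} is therefore
\begin{equation}\label{KA}
\frac{|b|^2}{15}\big(r^2g''+6rg'+10g\big)=\frac{|b|^2g}{15}\,(x^2-6x+10)\ge\frac{|b|^2g}{165}\,(1+x^2).
\end{equation}
The last inequality holds because $10x^2-66x+109>0$. Since $\sum_kq(k)|k|^2\ge\kappa N^2$, we conclude that
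\[
\Pi\ge\Big(\frac1{330}-\frac C\Lambda-o(1)\Big)\kappa N^2(1+x^2)g|b|^2 .
\]
Choose $\Lambda$ large, and then $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fail}]
Set $C_*=800\Lambda^2$ and drop the index $N$ from $\omega^N$ and $\tau^N$. Let
\[
\rho=T\wedge\tau\wedge\inf\{t<\tau:\ \|\omega(t)\|_{H^{-s}}\ge cN^{1/2-s}\},
\]
with $c$ to be chosen. The event in the theorem is contained in $\{\rho=T\}$, so it suffices to prove $\E\rho\le CN^{-1/2}$. We may assume $\|\omega_0\|_{H^{-s}}<cN^{1/2-s}$, since otherwise $\rho=0$.

\emph{Step 1: the linear drift.} The weight $g_2=(1+r/N)^{-2s}$ is admissible. The second sum in $\Phi_{g_2}$ vanishes unless $r<6N$, so $\Phi_{g_2}\le C\kappa N(N+r)g_2$. Put
\[
g=g_1-\vartheta g_2,\qquad F(\omega)=\<G\omega,\omega\>,\qquad D(\omega)=\sum_\xi(N+r)^2g_2|\hat\omega|^2,
\]
where $\vartheta\in(0,1)$. Since $2\nu\le\kappa/(400\Lambda^2)$, Lemmas \ref{lem-dynamo} and \ref{lem-Fourier} give
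\[
P_g(\omega)-2\nu\sum_\xi g\,r^2|\hat\omega|^2\ge\sum_\xi\Big(\frac{\kappa N^2}{400}g_1+\vartheta\big(2\nu r^2-C\kappa N(N+r)\big)g_2\Big)|\hat\omega|^2 .
\]
There is $r_0=r_0(\kappa/\nu)\ge1$ such that $2\nu r^2-C\kappa N(N+r)\ge\nu r^2$ for $r\ge r_0N$. For $r\le r_0N$ we have $g_1\ge e^{-r_0}$, so the first term dominates if $\vartheta$ is small. Hence the right side is at least $2c_1D(\omega)$, with $\vartheta,c_1>0$ depending only on $\nu$ and $\kappa$.

\emph{Step 2: the nonlinear term.} We have $|g|\le Cg_2\le CN^{2s}r^{-2s}$. Since $s\le\frac12$, we also have $(N+r)^2g_2\ge N(N+r)$, whence
\[
D(\omega)\ge N^2\|\omega\|^2,\qquad D(\omega)\ge N\|\omega\|_{H^{1/2}}^2 .
\]
The embeddings $L^{6/(3+2s)}\subset H^{-s}$, $H^{1-s}\subset L^{6/(1+2s)}$ and $H^{1/2}\subset L^3$ give
\[
\Big(\sum_{\xi\ne0}r^{-2s}|\widehat{\omega\times v}|^2\Big)^{1/2}\le C\|\omega\|_{H^{-s}}\|\omega\|_{H^{1/2}}.
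\]
Since $B(\omega)=\curl(\omega\times v)$, the Cauchy--Schwarz inequality yields
\[
2|\<B(\omega),G\omega\>|\le CD(\omega)^{1/2}N^s\|\omega\|_{H^{-s}}\|\omega\|_{H^{1/2}}\le CN^{s-1/2}\|\omega\|_{H^{-s}}D(\omega).
\]
Choose $c$ so small that this is at most $c_1D(\omega)$ on $[0,\rho)$. By \eqref{ItoG}, the drift of $F(\omega)$ is then at least $c_1N^2\|\omega\|^2$ on $[0,\rho)$.

On the same interval $F(\omega)\le CN^{2s}\|\omega\|_{H^{-s}}^2\le CN$, while $F(\omega_0)\ge-\|\omega_0\|^2$. Localize the martingale in \eqref{ItoG}, take expectations and use monotone convergence. We obtain
\begin{equation}\label{small}
\E\int_0^\rho\|\omega\|^2dt\le\frac CN .
\end{equation}

\emph{Step 3: the large scales persist.} Choose a smooth $\phi\in L^2$ with $\<\omega_0,\phi\>=1$. By \eqref{Ito}, the drift of $\<\omega,\phi\>$ is bounded by $C(\|\omega\|+\|\omega\|^2)$. Its quadratic variation has density
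\[
\sum_j\<\omega\times\sigma_j,\curl\phi\>^2\le\kappa\|\curl\phi\|_{L^\infty}^2\|\omega\|^2 .
\]
Hence \eqref{small} gives $\E\big[\mathbf 1_{\rho>t}\,|\<\omega(t),\phi\>-1|\big]\le CN^{-1/2}$ for $t\le T$. It follows that
\[
\P(\rho>t)\le\|\phi\|\,\E\big[\mathbf 1_{\rho>t}\|\omega(t)\|\big]+CN^{-1/2}.
\]
Integrating over $[0,T]$ and using \eqref{small} once more, we get $\E\rho\le CN^{-1/2}$.
\end{proof}

\end{document}
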